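\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{The dip and the ramp for the double scaled SYK model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dip-ramp-plateau shape of the average of $|\Tr e^{itH}|^2$ can be computed exactly for the Gaussian and Laguerre unitary ensembles, which serve as benchmarks for the Sachdev--Ye--Kitaev (SYK) model and its supersymmetric variant. We prove the dip and the ramp for the SYK models themselves, with $N$ Majorana fermions and interaction order $C\sqrt N\le q\le N/2$. This includes the double scaling limit at every sufficiently large fixed value of $q^2/N$. With a filter selecting bulk energies, the structure function equals the random matrix ramp, up to an additive error $e^{-cq}$, for all times $N^2\le t\le e^{cq}$. The filtered trace is then asymptotically a complex Gaussian. The proof is a resummation of the chord diagrams at finite $N$.
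\end{abstract}

\maketitle

\section{Introduction}

For a random Hamiltonian $H$ of dimension $D$, the graph of the average $\langle|\Tr e^{itH}|^2\rangle$ is a standard test for quantum chaos. It falls from $D^2$ to a minimum (the dip), rises linearly (the ramp), and levels off when $t$ is of order $D$ (the plateau). The last two features belong to the variance of the trace, called the structure function. Br\'ezin and Hikami \cite{BH} computed it for the Gaussian unitary ensemble. Forrester \cite{Fo} did so for the Laguerre unitary ensemble, by reducing it to an integral of the Jacobi density. In both cases the ramp is $t/2\pi$ times the length of the spectrum. For Wigner matrices, Cipolloni, Erd\H os and Schr\"oder \cite{CES} treated times $t\ll D^{5/11}$.

Much of the interest in these calculations comes from many body models. The dip-ramp-plateau picture became prominent through numerical work on the Sachdev--Ye--Kitaev (SYK) model \cite{C+}, and one motivation for \cite{Fo} was the supersymmetric SYK model \cite{HL}. Our aim is to establish the dip and the ramp for these models themselves.

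Let $N$ be even and $D=2^{N/2}$. Let $\psi_1,\dots,\psi_N$ be Hermitian $D\times D$ matrices with $\psi_j\psi_k+\psi_k\psi_j=2\delta_{jk}$. For a set $x=\{j_1<\dots<j_k\}$ put $\Psi_x=i^{k(k-1)/2}\psi_{j_1}\cdots\psi_{j_k}$. With independent standard Gaussians $g_x$, define
\begin{equation}
X=\frac1{\sqrt M}\sum_{|x|=q}g_x\Psi_x,\qquad M=\binom Nq,\qquad
H=X^b,\qquad b=\begin{cases}1,&q\text{ even},\\2,&q\text{ odd}.\end{cases}
\end{equation}
For $q$ even this is the SYK model. For $q$ odd it is the $\mathcal N=1$ supersymmetric model, with supercharge $X$. In the double scaling limit \cite{C+,BINT}, $N\to\infty$ with $\alpha=q^2/N$ fixed. Feng, Tian and Wei \cite[Theorems 1 and 2 and their proofs]{FTW} showed that the moments of the mean spectral density of $X$ then converge to those of an explicit law with support $[-E_*,E_*]$, where
\begin{equation}
E_*=2\big(1-(-1)^qe^{-2\alpha}\big)^{-1/2}.
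\end{equation}
Their result also covers $\alpha\to\infty$ with $q\le N/2$, the only case in which the law is a semi-circle.

The ramp of the SYK model has several derivations in the physics literature. Altland and Bagrets \cite{AB} used a sigma model, and Saad, Shenker and Stanford \cite{SSS} found a saddle point with the geometry of a wormhole. Large $q$ and double scaling are considered in \cite{KL,RY,Li}, and higher moments in \cite{LT}. The difficulty in making these arguments rigorous is one of accuracy. The ramp is of order $D^{-2}$ relative to the initial value. Non-universal fluctuations appear already at relative order $M^{-1}$ \cite{FTW2,BBNR}, and $M=D^{o(1)}$ under double scaling. Rigorous results on the model include a global central limit theorem \cite{FTW2}, the location of the spectral edge \cite{He,BKM}, and a local law with an application to the form factor \cite{BC}. To our knowledge none of them resolves the ramp. Among many body systems a ramp has been proved for dual-unitary circuits \cite{BKP}, and for a clock Hamiltonian built from them \cite{Ip}.

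The edges of the spectrum contribute $D^2$ times a power of $t$, which hides the ramp for an exponentially long time. As is customary \cite{GHST,SSS}, we remove them by a filter. Fix $\epsilon>0$ and let
\[
\mathcal I=[-E_*+\epsilon,E_*-\epsilon]\quad\text{if }4\mid q,\qquad
\mathcal I=\{x^b:\epsilon\le x\le E_*-\epsilon\}\quad\text{otherwise}.
\]
For a probability measure $\chi$ on $\mathcal I$ define
\begin{equation}
f(x)=\int e^{-(x-E)^2/2\sigma^2}\chi(dE),\qquad Z=\Tr f(H)e^{itH},\qquad
S_N(t)=\langle|Z|^2\rangle-|\langle Z\rangle|^2 .
\end{equation}
A point mass gives the Gaussian filter, and a uniform measure gives a smoothed macroscopic window. Set $\kappa=4$ for $q\equiv0\pmod4$, $\kappa=2$ for $q\equiv2\pmod4$, and $\kappa=8$ for $q$ odd.

\begin{theorem}\label{T}
There are absolute constants $\alpha_0,c_0>0$ such that the following holds for $N$ large and $\sqrt{\alpha_0N}\le q\le N/2$. Let
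\[
T=e^{c_0q},\qquad T^{-1}\le\sigma\le N^{-3/2},\qquad 0\le t\le T,\qquad
\mathcal R=T^{-5}\big(1+De^{-\sigma^2t^2/2}\big).
\]
With $\rho_N$ the probability density specified after Proposition \ref{P3}, we have
\begin{align}
\langle Z\rangle&=D\int f(E)e^{itE}\rho_N(E)\,dE+O(\mathcal R),\label{mean}\\
S_N(t)&=\kappa\,\frac t{2\pi}\int f(E)^2\,dE+O(\mathcal R^2).\label{ramp}
\end{align}
Every other joint cumulant of $Z$ and $\bar Z$, of order $p\ge2$, is $O(\mathcal R^p)$. The implied constants depend only on $\epsilon$ and $p$.
\end{theorem}

Note that $\mathcal R\le2T^{-5}$ once $t\ge\sqrt N/\sigma$. For $\sigma=N^{-3/2}$ this means $t\ge N^2$.

\begin{corollary}\label{C}
Let $N\to\infty$ under the assumptions of Theorem \ref{T}.
\begin{enumerate}
\item If $t\ge\sqrt N/\sigma$, then $\big(\frac{\kappa t}{2\pi}\int f^2\big)^{-1/2}Z$ converges, in distribution and in all moments, to a standard complex Gaussian.
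\item If $\chi$ is the point mass at $E$, then uniformly for $0\le t\le T$
\begin{equation}\label{dip}
\langle|Z|^2\rangle=(1+o(1))\Big(2\pi\sigma^2\rho_N(E)^2\,2^Ne^{-\sigma^2t^2}+\frac{\kappa\sigma t}{2\sqrt\pi}\Big).
\end{equation}
In particular, for $\sigma$ a power of $N$ the dip occurs at $t\sim\sqrt{N\log2}/\sigma$.
\end{enumerate}
\end{corollary}

\begin{remark}
1.~In random matrix theory a block of Dyson index $\beta$, with levels of multiplicity $d$, contributes $2d^2/\beta$ to $\kappa$. Our values agree with the symmetry classification in \cite{KW}. For example, odd $q$ corresponds to a Laguerre ensemble with $(\beta,d)=(1,2)$ or $(4,4)$.

2.~For $q$ proportional to $N$, the time $T$ is a positive power of $D$. The plateau is not reached, and small $\alpha$ (in particular fixed $q$) is not covered. The onset time in (\ref{dip}) is set by the filter and is not claimed to be the Thouless time.

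3.~Collapsing ladders to a skeleton is familiar from \cite{FS,EK}, and the ring diagrams which produce the ramp go back to Br\'ezin and Zee \cite{BZ}. The splitting into zero modes and massive modes is that of \cite{AB}. The new difficulty at fixed $\alpha$ is that a crossing of two chords costs only a constant factor. Crossings therefore have positive density along the ladders, and must be summed exactly.
\end{remark}

In Section \ref{S2} we bound the weights of chord diagrams and study the generating functions of the small connected ones. In Section \ref{S3} an arbitrary diagram is decomposed into a skeleton and chains of small diagrams, and Theorem \ref{T} is proved. Scaled limits, including Corollary \ref{C}, are the subject of Section \ref{S4}.

\section{Preliminaries}\label{S2}

The letters $c,C$ denote positive absolute constants which may change from line to line. They do not depend on $\alpha_0$ and $c_0$, which are chosen last. Constants $c_*,C_*$ may depend on $\epsilon$ and $p$.

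We identify subsets of $\{1,\dots,N\}$ with vectors in $\mathbb F_2^N$. Write $\one$ for the full set, $x\cdot y=|x\cap y|$, and $\|y\|=\min(|y|,N-|y|)$. The product $\Psi_x\Psi_y$ is a unimodular multiple of $\Psi_{x+y}$, and
\[
\Psi_x^2=1,\qquad\Psi_x\Psi_y=(-1)^{|x||y|+x\cdot y}\Psi_y\Psi_x,\qquad\Tr\Psi_x=D\delta_{x,0}.
\]
The linear anti-automorphism fixing each $\psi_j$ multiplies $\Psi_x$ by $\tau(x)=(-1)^{|x|(|x|-1)/2}$. Hence
\begin{equation}\label{rev}
\Psi_{x_k}\cdots\Psi_{x_1}=\tau(x_1+\dots+x_k)\,\tau(x_1)\cdots\tau(x_k)\,\Psi_{x_1}\cdots\Psi_{x_k}.
\end{equation}
Let $\varsigma$ be the value of $\tau$ on sets of size $q$, and let $\mu$ be the uniform probability measure on these sets. Put $\hat\nu(y)=\sum_x\nu(x)(-1)^{x\cdot y}$ and $\lambda=\hat\mu$. It is shown in \cite[proof of Lemma 5]{FTW} that for $q\le N/2$
\begin{equation}\label{kraw}
|\lambda(y)|\le e^{-\gamma\|y\|},\qquad\gamma:=\frac q{2N}.
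\end{equation}
We also note that $\alpha\le q/2\le\log M$.

\subsection{Weights of pairings}
Let $\pi$ be a pairing of $\{1,\dots,2n\}$. Its pairs are called chords. Let $A$ be the matrix over $\mathbb F_2$ with $A_{ee'}=1$ exactly when the chords $e,e'$ cross. Give the chords independent labels $x_e$ of law $\mu$, and write $\Psi_{x_e}$ at both ends of $e$. The resulting word equals the scalar
\[
s_\pi=\prod_{e<e'}(-1)^{A_{ee'}(q+x_e\cdot x_{e'})}.
\]
Define
\[
\Theta(\pi)=\sup\Big\{\Big|\Big\langle s_\pi\prod_e\phi_e(x_e)\Big\rangle\Big|:\ \|\phi_e\|_{L^2(\mu)}\le1\Big\}\le1 .
\]
Let $U,V$ be disjoint sets of chords, and condition on all other labels. The average becomes a bilinear form in a function of $(x_e)_{e\in U}$ and a function of $(x_{e'})_{e'\in V}$. Bounding the operator norm of its kernel by the Schatten $4$-norm gives
\begin{equation}\label{CS}
\begin{gathered}
\Theta(\pi)^4\le\Phi(\mu*\mu,\mu*\mu),\\
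\Phi(\nu,\nu'):=\sum_x\prod_{e\in U}\nu(x_e)\prod_{e'\in V}\nu'(x_{e'})\prod_{e\in U,\,e'\in V}(-1)^{A_{ee'}x_e\cdot x_{e'}}.
\end{gathered}
\end{equation}

To each diagonal matrix $\Delta$ over $\mathbb F_2$ we attach a graph $\Gamma$. Let gap $j$ lie between the points $j$ and $j+1$, with $j$ taken modulo $2n$. A chord $e=\{j<k\}$ identifies the gaps
\[
j\sim k-1,\ \ j-1\sim k\quad(\Delta_{ee}=0),\qquad\qquad j-1\sim k-1,\ \ j\sim k\quad(\Delta_{ee}=1).
\]
The vertices of $\Gamma$ are the resulting equivalence classes, and $e$ is an edge joining the vertices of the gaps $j-1$ and $j$. Reading the points in order gives a closed walk which uses each edge twice. The degree of a vertex is its number of gaps.

By a \emph{class} we shall mean a maximal set of chords having the same non-zero row in $A+\Delta$. Part (a) below is a form of the Cohn--Lempel formula; see \cite{Tr}.

\begin{proposition}\label{P1}
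{\rm(a)} The rank of a set of rows of $A+\Delta$ is the cycle rank of the graph obtained from $\Gamma$ by contracting all the other edges.

{\rm(b)} Let $r$ be the maximum of $\rk A_{UV}$ over disjoint $U,V$. There is a $\Delta$ with $\rk(A+\Delta)\le3r$.

{\rm(c)} For this $\Delta$ we have $\Theta(\pi)\le e^{-c\Sigma}$, where $\Sigma=\sum_{\mathcal U}\min(\alpha|\mathcal U|,\log M)$ is a sum over classes. In particular, if $n_\times$ chords take part in a crossing, then
\begin{equation}\label{cross}
\Theta(\pi)\le\exp\big(-c\min(\alpha n_\times,\log M)\big).
\end{equation}
\end{proposition}

\begin{proof}
(a) For $\xi\in\mathbb F_2^n$ let $h_j$ be the sum of $\xi_e$ over the points $1,\dots,j$, where $e$ is the chord at the point. If $e=\{j<k\}$, then $\xi_e=h_{j-1}+h_j=h_{k-1}+h_k$ and $(A\xi)_e=h_j+h_{k-1}$. So $(A+\Delta)\xi=0$ exactly when $h$ is a function on the vertices, and every such function with $h_0=0$ arises. Thus the linear relations among the rows are the edge cuts of $\Gamma$. The cuts contained in a set of edges are the cuts of the graph with the other edges contracted, which gives (a).

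(b) Take $A_{UV}$ invertible of size $r$, and let $V_0$ be the set of remaining chords. By maximality, the Schur complement of $A_{UV}$ in $A_{U\cup V_0,V\cup V_0}$ is diagonal. Choose $\Delta$ to cancel it. The submatrix then has rank $r$, and it omits only $r$ rows and $r$ columns.

(c) Suppose that $U$ is a disjoint union of non-empty sets $U_i$, that the rows of $A_{UV}$ are constant on each $U_i$, and that these constant rows are linearly independent. Summing over the labels in $U$ turns (\ref{CS}) into $\Theta^4\le\langle\prod_i\lambda(u_i)^{2|U_i|}\rangle$. Here the $u_i$ are linearly independent combinations of independent variables of law $\mu*\mu$. Since $\mu*\mu\le M^{-1}$, any $j$ of them take prescribed values with probability at most $M^{-j}$ (this is the argument of Odlyzko \cite{Od}). At most $2(16eN/q)^{q/16}\le M^{1/2}$ vectors have $\|u\|\le q/16$, and all others have $\lambda(u)^2\le e^{-\alpha/16}$. Therefore
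\begin{equation}\label{odl}
\Theta^4\le\prod_i\big(e^{-\alpha|U_i|/16}+M^{-1/2}\big)\le\exp\Big(-\frac1{32}\sum_i\min(\alpha|U_i|,\log M)\Big).
\end{equation}
Put $g=\rk(A+\Delta)$. The submatrix used in (b) gives $\Theta\le e^{-c\alpha g}$.

Next, any $j$ classes have rank at least $j/3$. To see this, keep one edge from each and contract the rest. The resulting graph has no cut of size one or two, so it has one vertex or all its degrees are at least three, and (a) applies. Now let $V$ index a column basis of $A+\Delta$, and order the non-empty sets $\mathcal U\setminus V$ by decreasing size. Greedy selection yields a family $U_i$ with independent rows and
\[
\sum_i\min(\alpha|U_i|,\log M)\ge(\Sigma-\alpha g)/3.
\]
The rows stay independent on restriction to $V$, where they agree with those of $A$. So (\ref{odl}) gives $\Theta\le e^{-c(\Sigma-\alpha g)}$. The geometric mean of the two bounds proves (c).
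\end{proof}

The number of pairings grows factorially, but the weights compensate for this. The count below uses a dyadic contraction of the kind introduced by Klazar \cite{Kl}.

\begin{proposition}\label{P2}
There is an absolute $c_1>0$ such that $\sum_\pi\Theta(\pi)^{1/4}\le C^n$ for $1\le n\le e^{c_1q}$, the sum being over all pairings with $n$ chords.
\end{proposition}

\begin{proof}
Put $\eta=1-e^{-2\gamma}\in[\gamma,2\gamma]$. Let $\beta$ be the law of a vector whose coordinates are independently a uniform bit with probability $\eta$, and zero otherwise. Then $\hat\beta(y)=e^{-2\gamma|y|}$. The restriction $\beta_0$ of $2\beta$ to even sets satisfies $\hat\beta_0(y)=\hat\beta(y)+\hat\beta(y+\one)\ge\lambda(y)^2$.

Among non-negative measures with non-negative transforms, $\Phi$ increases if either argument, or its transform, is increased. Replace $\mu*\mu$ by $\beta_0$ and then by $2\beta$, in each argument in turn. The coordinates become independent, and for any partition $U,V$ of the chords
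\[
\Theta^4\le\Phi(2\beta,2\beta)=2^n\big\langle2^{-\rk A_{U'V'}}\big\rangle^N .
\]
Here $U',V'$ retain each element of $U,V$ independently with probability $\eta$.

A monotone submodular function $Y$ of a set, with $Y(\emptyset)=0$ and increments at most one, is self-bounding. For a random set with independent elements it therefore satisfies $\langle e^{-\theta Y}\rangle\le\exp(-(1-e^{-\theta})\langle Y\rangle)$ for $\theta\ge0$ \cite[Theorem 6.12]{BLM}. Apply this to the rank as a function of $U'$, and then to its mean as a function of $V'$. The result is $\langle2^{-\rk}\rangle\le e^{-\langle\rk\rangle/3}$. Some partition does at least as well as a uniformly random one, so
\begin{equation}\label{energy}
\Theta^4\le2^ne^{-\alpha\mathcal E/12},\qquad\mathcal E:=\eta^{-2}\langle\rk A_{U'V'}\rangle,
\end{equation}
where now each chord is put in $U'$, or in $V'$, with probability $\eta/2$ each.

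Let $k<4n$ be a power of two. Divide the points into at most $4n/k$ consecutive blocks of length $k$, the last possibly shorter. Let $n_k$ be the number of pairs of distinct blocks joined by a chord, and choose one chord for each pair. Consider the pairing formed by $j$ of the chosen chords, with any $\Delta$. A vertex of degree one or two must contain a block boundary, since otherwise a chord would lie in one block or two chords would join the same blocks. So there are at most $4n/k+2j/3$ vertices. By Proposition \ref{P1}(a),(b), this pairing has $3r\ge j/3-4n/k$.

Construct $U',V'$ by first keeping each chord with probability $\eta'=\max(\eta,k^{-1/2})$, and then thinning further. If the rows and columns of a matrix of rank $r$ are retained independently with probability $\eta/2\eta'$, the mean rank is at least $(\eta/2\eta')^2r$. Hence $12\eta'^2\mathcal E\ge\eta'n_k/3-4n/k$, and so
\[
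n_k\le36\eta'\mathcal E+12nk^{-1/2}.
\]
A pairing can be encoded by descending through the scales. For each pair of blocks, equal or not, joined by a chord, record which of the at most four pairs of half blocks are so joined. This takes at most $4\sum_k(n_k+4n/k)$ binary digits. So the number of pairings with $s\le\mathcal E<s+1$ is at most $\exp(Cn+Cs(1+\eta\log4n))$. Since $1+\eta\log4n\le2+c_1\alpha$, summing (\ref{energy}) to the power $1/16$ proves the claim, for $c_1$ small and $\alpha_0$ large.
\end{proof}

\subsection{Small connected pairings}
The components of a pairing are those of the graph with adjacency matrix $A$. A pairing is connected exactly when no proper non-empty interval is a union of chords. Put
\[
\ell=\lceil(N/q)\log N\rceil,\qquad\Lambda=\ell^{-1}\log M .
\]
From $(N/q)^q\le M\le N^q$ we get $\min(\alpha/8,N^{1/3})\le\Lambda\le\alpha$. A set of at most $\ell$ chords is called \emph{small}. By (\ref{cross}) and Proposition \ref{P2}, the connected pairings $B$ with $n$ chords satisfy
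\begin{equation}\label{small}
\sum_B\Theta(B)^{1/2}\le\delta^n\quad(2\le n\le\ell),\qquad\delta:=Ce^{-c\Lambda}.
\end{equation}
Here $\delta$ is as small as we please when $\alpha_0$ is large. With the same range of summation define
\[
R_n=\sum_B\langle s_B\rangle,\qquad J(m)=\frac1m+\sum_{n=1}^\ell R_nm^{2n-1}.
\]

\begin{proposition}\label{P3}
There are a real $a=1+O(\delta)$ and an odd function $m(w)=w(1+O(\delta))$, analytic for $|w|\le3$ and real on the real axis, such that
\begin{equation}\label{unif}
J(m(w))=a(w+1/w).
\end{equation}
The formula $u_N(2a\cos\theta)=\pi^{-1}\operatorname{Im}m(e^{i\theta})$, $0\le\theta\le\pi$, defines a probability density on $[-2a,2a]$. Its $k$-th moment is the sum of $\langle s_\pi\rangle$ over the pairings of $k$ points whose components are all small. Also $2a-E_*\to0$ as $N\to\infty$, uniformly in $q$.
\end{proposition}

\begin{proof}
By (\ref{small}), $mJ(m)=1+m^2+O(\delta)$ for $|m|\le10$. So $J$ has a real critical point $m_c=1+O(\delta)$, and we put $2a=J(m_c)$. The even polynomial $m^2(J^2-4a^2)=(1-m^2)^2+O(\delta)$ has double zeros at $\pm m_c$ and, by Rouch\'e's theorem, no others in the disc. It is thus the square of an even analytic function $s(m)=1-m^2+O(\delta)$. Then $w=2am/(mJ+s)=m(1+O(\delta))$ solves (\ref{unif}), and we invert this map.

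Let $M_k$ be the stated sum over pairings, and $\mathsf m(z)=\sum_kM_kz^{-k-1}$. The weight $\langle s_\pi\rangle$ is multiplicative over components. Singling out the component of the first point gives $J(\mathsf m(z))=z$, the usual relation between moments and free cumulants. So $\mathsf m(z)=m(w)$ for $z=a(w+1/w)$, $|w|<1$, and Stieltjes inversion gives $u_N$.

We have $\operatorname{Im}m(e^{i\theta})=(1+O(\delta))\sin\theta$, so $u_N$ is comparable to the semi-circle on $[-2a,2a]$. Its moments equal $D^{-1}\langle\Tr X^k\rangle$ for $k\le2\ell$. Along any sequence on which $\alpha$ converges in $[\alpha_0,\infty]$ and $q$ has fixed parity, $u_N$ therefore tends weakly to the law of \cite{FTW}. By comparability, $2a$ tends to the edge of that law.
\end{proof}

The density $\rho_N$ in Theorem \ref{T} is the image of $u_N$ under $x\mapsto x^b$.

A \emph{bead} is a small connected pairing $B$ with its $2n$ points split into a first arm of $j$ points and a second arm of $2n-j$ points, $1\le j<2n$. The chords joining the arms are its \emph{rungs}, and there is at least one. If $v$ is the sum of the labels of the rungs, the tensor product of the words on the two arms is $s_B\Psi_v\otimes\Psi_v$. Define measures on $\mathbb F_2^N$ by
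\[
\hat\nu_B(y)=\big\langle s_B(-1)^{v\cdot y}\big\rangle,\qquad K=\sum_{\text{beads }B}m_1^jm_2^{2n-j}\nu_B,\qquad m_i=m(w_i).
\]

\begin{proposition}\label{P4}
We have
\begin{equation}\label{Kdecay}
\sum_B4^n|\hat\nu_B(y)|\le Ce^{-c\gamma\|y\|}.
\end{equation}
Also $\hat K(y+\one;m_1,m_2)=\hat K(y;(-1)^qm_1,m_2)$, and for $|w_1|,|w_2|\le1+\gamma/8$
\begin{equation}\label{gap}
1-\hat K(0)=(1+O(\delta))(1-w_1w_2),\qquad|1-\hat K(y)|\ge c\gamma\quad(y\ne0,\one).
\end{equation}
\end{proposition}

\begin{proof}
If $(n-1)q\le\|y\|/2$, average first over the label of one rung. By (\ref{kraw}) this gives $|\hat\nu_B(y)|\le e^{-\gamma\|y\|/2}$. Otherwise (\ref{cross}) gives $|\hat\nu_B(y)|\le\Theta(B)\le e^{-c\gamma\|y\|}$. In both cases $|\hat\nu_B(y)|\le\Theta(B)^{1/2}e^{-c\gamma\|y\|}$, so (\ref{Kdecay}) follows from (\ref{small}). The symmetry holds because the number of rungs has the parity of $j$.

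Summing over $j$ gives the exact identity
\[
1-\hat K(0)=-m_1m_2\frac{J(m_1)-J(m_2)}{m_1-m_2}=a\,\frac{m_1m_2}{w_1w_2}\,\frac{w_1-w_2}{m_1-m_2}\,(1-w_1w_2),
\]
which is the first part of (\ref{gap}).

For the second part we may assume $0<|y|\le N/2$. Write $\lambda=\lambda(y)$ and $\phi_e=(-1)^{x_e\cdot y}-1$, so that $\langle\phi_e\rangle=\lambda-1$ and $\langle\phi_e^2\rangle=2(1-\lambda)$. With all indices running over rungs,
\[
(-1)^{v\cdot y}=1+\sum_e\phi_e+\sum_{e<e'}\phi_e\phi_{e'}\prod_{e''>e'}(1+\phi_{e''}).
\]
By permutation symmetry, the mean of $s_B$ given one label does not depend on that label. Hence $|\hat\nu_B(y)-\hat\nu_B(0)|\le n^2(1-\lambda)\Theta(B)$. With $u=w_1w_2$, separating the term $n=1$ gives
\[
1-\hat K(y)=1-u\lambda+O(\delta)\big(|1-u|+1-\lambda\big).
\]
Now $|u|\le1+\gamma/3$ and $1-|\lambda|\ge2\gamma/3$, so $|1-u\lambda|\ge(1-|\lambda|)/2\ge\gamma/3$. The bound $\lambda\ge1-2q|y|/N$ together with (\ref{kraw}) shows $\lambda\ge-e^{-1/4}$. Thus $1-\lambda$, and with it $|1-u|$, is at most $C|1-u\lambda|$. The error term is therefore absorbed.
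\end{proof}

Fix $L=C_1\ell$, where $C_1\ge20$ is an integer constant such that $c\gamma L\ge\log N$ for the $c$ of (\ref{Kdecay}). Then
\begin{equation}\label{mix}
\sum_y\Big(\sum_B4^n|\hat\nu_B(y)|\Big)^r\le2C^r(1+1/N)^N\le 6C^r\qquad(r\ge L).
\end{equation}

\section{Calculation of the cumulants}\label{S3}

\subsection{Reduced diagrams}
Draw $p$ oriented circles carrying $k_1,\dots,k_p\ge1$ numbered points. The gap between the last and first points of a circle is its \emph{root}. A \emph{diagram} is a pairing of all the points whose chords link the $p$ circles together. Its weight $W(\pi)$ is the average over labels of the product of the traces of the $p$ words. By Wick's theorem, the joint cumulant of $\Tr X^{k_1},\dots,\Tr X^{k_p}$ is the sum of these weights.

An \emph{arc} is a non-empty string of cyclically consecutive points on one circle. A set of points is \emph{closed} if it is a union of chords. A diagram is \emph{reduced} if it has no small closed arc.

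Delete small closed arcs from a diagram for as long as possible. The order does not matter, because after one deletion what remains of any other small closed arc is still one, or is empty. The diagrams leading to a given reduced diagram are obtained by filling its gaps with arbitrary pairings whose components are small, and each filling multiplies the weight by its own $\langle s_\pi\rangle$. A filling with $j$ points in the root gap offers $j+1$ positions for the root. Give a circle with $k'$ points in all the factor $z^{-k'-1}$. A circle with $k$ surviving points then has generating function $-\mathsf m'(z)\mathsf m(z)^{k-1}$. Consequently, for polynomials $F_i$,
\begin{equation}\label{cum}
\operatorname{Cum}\big(\Tr F_1(X),\dots,\Tr F_p(X)\big)=\delta_{p,1}D\int F_1u_N
+\sum_{\pi\text{ reduced}}W(\pi)\prod_{j=1}^p\oint F_j(J(m_j))\,m_j^{k_j}\frac{dm_j}{2\pi im_j},
\end{equation}
with small contours around the origin. The first term comes from the diagrams which are deleted entirely. A diagram contributes to the sum only if $k_j\le\deg F_j$ for all $j$.

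\subsection{Chains and skeletons}
A \emph{chain} is a pair of disjoint directed arcs, its arms, cut into consecutive non-empty pieces $P_1,\dots,P_r$ and $Q_1,\dots,Q_r$. We require each $P_j\cup Q_j$ to be closed, and to be a bead when read along $P_j$ and then backwards along $Q_j$. Interchanging the arms, or reversing both, is regarded as giving the same chain. The chain is \emph{twisted} if its arms run both with or both against the orientation. It is \emph{root-free} if neither arm passes over a root. A bead of a chain is understood to carry its arms and its twist.

An initial part of a bead is the union of an initial segment of $P_j$ and one of $Q_j$, either possibly empty. Final parts are defined likewise. Connectedness implies that
\begin{equation}\label{irr}
\text{a bead has no proper non-empty closed initial or final part.}
\end{equation}
Conversely, in a reduced diagram a small closed pair of arcs with this property is a bead, since no closed interval can lie within one arm.

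Call a bead \emph{deep} if some root-free chain contains it and at least $L$ beads on each side of it. A \emph{run} is a maximal sequence of consecutive deep beads.

\begin{proposition}\label{P5}
In a reduced diagram the following hold.
\begin{enumerate}
\item[(i)] Let $B$ be a bead of a chain $\mathcal C$, with at least $10\ell$ beads on each side. If a bead $B'$ of a chain $\mathcal C'$ with more than $8\ell$ points meets $B$, then $B'=B$.
\item[(ii)] Two root-free chains with a common bead lie in a single root-free chain.
\item[(iii)] Distinct runs are disjoint, and a diagram with $n$ chords has at most $n/L$ runs.
\item[(iv)] If a run is replaced by any non-empty sequence of beads, the new diagram is reduced. Its runs are the new sequence and the other runs of the old diagram.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Give the points of the $j$-th bead of $\mathcal C$ height $j$, with $B$ at height zero. Shorten $\mathcal C'$, keeping $B'$, until it has more than $8\ell$ and at most $10\ell$ points. Any two of its points are joined by fewer than $10\ell$ steps along chords and arms, and a step changes the height by at most one. So each arm of $\mathcal C'$ lies in an arm of $\mathcal C$. A whole piece $P_j$ or $Q_j$ of $\mathcal C$ can lie in $\mathcal C'$ only if $\mathcal C'$ contains a rung of $\mathcal C$ of height $j$.

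If both arms of $\mathcal C'$ lay in the same arm of $\mathcal C$, it would contain no rung of $\mathcal C$. Each arm would meet at most two heights, allowing only $8\ell$ points. If instead the twists differed, the height would increase along one arm of $\mathcal C'$ and decrease along the other. Rungs in different beads of $\mathcal C'$, and hence all its rungs, would have the same height. This allows only three heights and $6\ell$ points.

So the arms of $\mathcal C'$ may be taken to follow those of $\mathcal C$ in the same direction. The lowest points of a bead of $\mathcal C'$ form a closed initial part, so by (\ref{irr}) each such bead has constant height. One of them has non-zero height, say positive. The points of height zero in $\mathcal C'$ from $B'$ onwards then form a non-empty closed final part of $B$, and those after $B'$ form a proper one. By (\ref{irr}), $B'=B$.

(ii) Cut the circles at their roots. We first show that a bead $B$ has at most one successor in a given direction. Let $B^1=(P^1,Q^1)$ and $B^2=(P^2,Q^2)$ be two. If $P^1$ meets $Q^2$, these arcs start from the two ends of the interval $I$ between the arms of $B$, so $I=B^1\cup B^2$. Then either $I\setminus B^1\subset Q^2$, or $I=B^1$ itself, is a small closed arc, which is excluded. The same applies to $P^2$ and $Q^1$. So $B^1\cap B^2$ is a closed initial part of both beads, and they coincide.

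It remains to see that a bead after $B$ in one chain cannot meet a bead before $B$ in the other. They could meet only in the interval between the arms of $B$, and only in the twisted case. Each then has exactly one arm in that interval, so their intersection would be a small closed arc.

(iii) By (ii), a run consists of all but the first and last $L$ beads of a maximal root-free chain. At least $2L-20\ell\ge L$ beads of this chain, including those of the run, have $10\ell$ beads on each side. By (i) and (ii), such beads are disjoint for different runs.

(iv) A new small closed arc would meet one of the new beads. It would lie in one arm of the surrounding chain, and so would cut a closed interval out of one arm of that bead. This contradicts connectedness, so the new diagram is reduced. The new beads are deep.

Let $B$ be a deep bead of either diagram which is not among the exchanged beads. By (i) it is disjoint from them. If a chain showing that $B$ is deep avoids them, it exists in both diagrams. Otherwise (i) and (ii) place $B$ and the exchanged beads in one root-free chain, with $L$ further beads at each end, and this persists under the exchange. So $B$ is deep in both diagrams.
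\end{proof}

A \emph{skeleton} is a reduced diagram whose runs have at most $L$ beads, with some of the runs of length one marked. Direct each run so that its earlier arm, in the numbering of circles and points, follows the orientation. By Proposition \ref{P5}, every reduced diagram arises exactly once by inserting, after each marked bead of a skeleton, an arbitrary sequence of at least $L$ beads. A root-free chain in a skeleton has at most $3L$ beads.

\begin{proposition}\label{P6}
Cut the circles of a skeleton with $n$ chords into at most $3p$ root-free arcs. Lay these end to end, in any order and with any directions. The resulting pairing $\tilde\pi$ satisfies $\Theta(\tilde\pi)\le e^{-c\Lambda n}M^{Cp}$.
\end{proposition}

\begin{proof}
Take $\Delta$ and $\Gamma$ for $\tilde\pi$ as in Proposition \ref{P1}(c). Let $u$ be the number of chords in classes of size at most $\ell$, and let $h$ be the number of larger classes. Then $\Sigma\ge\Lambda(u+\ell h)$, so it suffices to prove
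\begin{equation}\label{count}
n\le C(u+\ell h+\ell p).
\end{equation}
Contract these $u$ edges. By Proposition \ref{P1}(a) the resulting graph has cycle rank at most $h$. Call a vertex special if it has absorbed at least $\ell$ edges, or contains a gap where two of the arcs meet (including gap $0$). The number $s$ of special vertices satisfies $1\le s\le3p+u/\ell$.

Every vertex of degree one is special, since otherwise it would give a small closed arc. So at most $2h+s$ vertices have degree three or more. The edges therefore split into at most $3h+2s$ paths whose interior vertices have degree two and are not special.

The closed walk visits each such interior vertex twice. It either passes through on both visits or turns back on both. It turns back at no more than one vertex of a path, as it would be trapped between two. Consider a portion of a path with no turning vertex, with edges $e_1,\dots,e_j$. The two passages of the walk are disjoint root-free arcs of the skeleton, of the form
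\[
e_1P_1e_2P_2\cdots e_j\qquad\text{and}\qquad e_1Q_1e_2Q_2\cdots e_j .
\]
Each $P_i\cup Q_i$ is small and closed, possibly empty. Repeatedly removing a minimal non-empty closed initial part splits it into beads. We obtain a root-free chain with at least $j$ beads, so $j\le3L$. Thus $n-u\le6L(3h+2s)$, which gives (\ref{count}).
\end{proof}

A diagram with $p=2$ is a \emph{necklace} if it has a chain whose arms are the two whole circles. By Proposition \ref{P5}(i), a deep bead of a reduced necklace is a bead of every such chain. This has two consequences. First, replacing a run preserves the property of being a necklace. Second, the twist and the cyclic sequence of beads are unique when there is a deep bead, since the beads are the components of the pairing obtained by cutting the chain there. Let $\mathcal N$ be the set of reduced necklaces having a run of more than $L$ beads. These are exactly the diagrams arising from the skeletons which are necklaces and have a mark. We call those skeletons \emph{principal}.

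\subsection{Proof of Theorem \ref{T}}
Put $F(z)=f(z^b)e^{itz^b}$, so that $Z=\Tr F(X)$. Let each of $F_1,\dots,F_p$ be $F$ or $F^*(z)=\overline{F(\bar z)}$.

\medskip\noindent\emph{Polynomial approximation.}
For fixed $R$ we have $|F(z)|\le e^{O(T^2)}$ on the strip $|\operatorname{Im}z|\le R$. Let $d$ be an even integer within $2$ of $T^3$, and let $P$ be the Taylor polynomial of $F$ of degree $d-1$. Cauchy's estimates bound $|F-P|$ by $e^{O(T^2)}(|x|/R)^d$ at real $x$, and by $e^{O(T^2)}(3/R)^d$ for $|z|\le3$. Take $c_0<c_1/4$, so that Proposition \ref{P2} gives $\langle\Tr X^{pd}\rangle\le DC^{pd}$. For $R$ a large constant it follows that
\[
\langle|\Tr(F-P)(X)|^p\rangle\le e^{-pd},\qquad\sup_{|z|\le3}|F-P|\le e^{-d}.
\]
We apply (\ref{cum}) to the Taylor polynomials and group the diagrams by skeleton. Skeletons with more than $pd$ chords contribute nothing, and we discard the non-principal ones among them. The generating functions found below are analytic for $|w_j|<1$, so the contours can be moved to $|w_j|=e^{-1/T}$. Their sum there is at most $C_*D^{p+1}$, by the bounds below. We may then restore the functions $F_j$, with a total error $O(e^{-d/2})$.

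\medskip\noindent\emph{A contour estimate.}
Write $w=e^{i\theta}$ and $\zeta=(2a\cos\theta)^b$. Let $\mathcal O$ be the union of the circle $|w|=e^{-1/T}$ and the discs of radius $N^{-1/2}\le\gamma/8$ about the points of the unit circle where $\zeta\in\mathcal I$. By Proposition \ref{P3} these discs stay away from $\pm1$, and also from $\pm i$ unless $4\mid q$. We claim that $|F_j(2a\cos\theta)|\le C$ on the contour, and that for $\phi$ analytic near $\mathcal O$
\begin{equation}\label{contour}
\Big|\oint F_j(2a\cos\theta)\,\phi(w)\frac{dw}w\Big|\le C_*\varepsilon\sup_{\mathcal O}|\phi|,\qquad\varepsilon:=e^{-\sigma^2t^2/2}+e^{-N}.
\end{equation}
It suffices to treat $F$, with $\chi$ the point mass at $E$. Then
\[
|F|=\exp\Big(-\frac{(\operatorname{Re}\zeta-E)^2-(\operatorname{Im}\zeta)^2}{2\sigma^2}-t\operatorname{Im}\zeta\Big),
\]
and $\operatorname{Im}\zeta=O(1/T)$ on the contour. Let $\varrho=c_*N^{-1/2}$. The parts of the contour with $|\operatorname{Re}\zeta-E|\ge\varrho$ have $|F|\le Ce^{-c_*N^2}$. On each remaining part $\zeta$ is a local coordinate. We deform that part, within one of the discs, to the other three sides of a rectangle of height $y=\min(\sigma^2t,\varrho/2)$. On the vertical sides $|F|\le Ce^{-c_*N^2}$, and on the top $|F|\le e^{-y^2/2\sigma^2}$. This proves (\ref{contour}).

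\medskip\noindent\emph{Summing the inserted beads.}
Consider an untwisted marked bead with arms on circles $i$ and $j$, possibly equal. Sum over the inserted sequences, with a factor $m_i$ or $m_j$ for each point, and average over their labels. The effect is to insert at the two places
\[
\sum_v\nu(v)\,\Psi_v\otimes\Psi_v,\qquad\hat\nu=\frac{\hat K^L}{1-\hat K},\qquad K=K(\,\cdot\,;m_i,m_j).
\]
For a twisted bead, (\ref{rev}) shows that $m_j$ becomes $\varsigma m_j$ and that a factor $\tau(v)$ appears. Split
\[
\nu(v)=D^{-2}\hat\nu(0)+D^{-2}\hat\nu(\one)(-1)^{|v|}+\nu^{\rm reg}(v)
\]
into two \emph{singular} parts and a regular part. By Proposition \ref{P4}, the regular part is analytic for $|w_i|,|w_j|\le1+\gamma/8$. By Parseval's identity and (\ref{mix}),
\[
\sum_v|\nu^{\rm reg}(v)|\le\Big(\sum_{y\ne0,\one}|\hat\nu(y)|^2\Big)^{1/2}\le C^L/\gamma\le C^LT .
\]
The singular parts have poles only at $w_iw_j=\pm1$, and only at $w_iw_j=1$ if $4\mid q$. Their total variation is at most $C^LT$ on the contours. If $i=j$ they are analytic, with the same bound, on all of $\mathcal O$.

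\medskip\noindent\emph{Skeletons which are not principal.}
Fix such a skeleton, with $n\le pd$ chords, and choose one of the three parts at each mark. Join two distinct circles if a singular part runs between them. Suppose that this graph has $p_0$ isolated circles and $p_1$ other components. The term under consideration is analytic on $\mathcal O$ in the variable of each isolated circle, so (\ref{contour}) supplies a factor $(C_*\varepsilon)^{p_0}$.

Take a spanning forest of the graph, and perform the sum over $v$ on each of its edges. If $Y,Y'$ are words and $Y'$ is proportional to $\Psi_{v'}$, then
\[
D^{-2}\sum_v\xi(v)\Tr(Y\Psi_v)\Tr(Y'\Psi_v)=D^{-1}\xi(v')\Tr(YY').
\]
Here $\xi(v)$ is $1$, $(-1)^{|v|}$, $\tau(v)$ or $(-1)^{|v|}\tau(v)$. By (\ref{rev}), the factor $\xi(v')$ at most reverses $Y'$ and attaches a sign to each letter. We are left with $p_0+p_1$ traces, one for each component. On normalising them, the total power of $D$ is $D^{p_0}D^{-(p-p_0-2p_1)}$. Cut each of these cyclic words at a root and concatenate them. The chords of the skeleton then form a pairing $\tilde\pi$ of the kind in Proposition \ref{P6}.

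Fix the remaining variables $v$. The product of the normalised traces equals $s_{\tilde\pi}$, times signs which each depend on one label, times the indicator that the labels in each word sum to zero. The indicator is an average of characters, so the mean over the labels is at most $\Theta(\tilde\pi)$ in modulus. It is also at most $M^{1-p_0-p_1}$. Indeed, the chords link the words together, and the indicator determines the labels on a spanning tree from the others. Since $D\ge M^{1/2}$, the mean including the powers of $D$ is at most $D^{p_0}\Xi$, where
\[
\Xi=\min\big(\Theta(\tilde\pi),\,M^{1-(p+p_0)/2}\big).
\]

We claim that $\Xi\le M^{-cp}$. This is clear if $p\ge3$ or $p=p_0=2$. In the two remaining cases it suffices, by (\ref{cross}), to show that $\tilde\pi$ has a component which is not small. For $p=1$, some component is a closed arc, and it is not small because the skeleton is reduced. For $p=2$ and $p_0=0$, suppose that all components are small. If one lay on a single circle, then so would those nested inside it, and an innermost one would be a small closed arc. So each component meets both circles. As components do not cross, they are then the beads of a chain covering both circles. The skeleton would be principal, contrary to assumption.

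A weighted geometric mean of this bound, the bound $\Xi\le\Theta(\tilde\pi)$ and Proposition \ref{P6} gives
\[
\Xi\le\Theta(\tilde\pi)^{1/4}e^{-c\Lambda n}M^{-cp}.
\]
There are at most $n/L$ marks. A given $\tilde\pi$ arises from at most $C_*n^{3p}4^{n/L}\le C_*C^n$ choices of skeleton and parts. The points of the skeleton contribute at most $4^n$ through the factors $m_j$. By Proposition \ref{P2}, the total contribution to (\ref{cum}) is at most
\begin{equation}\label{error}
C_*(1+D\varepsilon)^pM^{-cp}\sum_{n\ge1}C^n(C^LT)^{n/L}e^{-c\Lambda n}.
\end{equation}
We have $T^{1/L}\le e^{c_0\Lambda}$ and $T\le M^{2c_0}$. Choose $c_0$ small and $\alpha_0$ large, independently of $p$. Then the series is bounded and (\ref{error}) is $O(\mathcal R^p)$. This proves (\ref{mean}) and the assertion for $p\ge3$.

\medskip\noindent\emph{The necklaces.}
Put $\mathcal D_j=m_j\partial/\partial m_j$, which counts the positions of the root on circle $j$. We have $\sum_vK^{*r}(v)(\Tr\Psi_v)^2=\sum_y\hat K(y)^r$. A necklace with $r\ge7L$ beads is reduced and contains a root-free chain of more than $3L$ beads, so it belongs to $\mathcal N$. By the uniqueness noted above, these necklaces have generating function
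\[
\sum_{r\ge7L}\frac1r\,\mathcal D_1\mathcal D_2\sum_y\Big(\hat K(y;m_1,m_2)^r+\hat K(y;m_1,\varsigma m_2)^r\Big).
\]
The other members of $\mathcal N$ have $L<r<7L$. By (\ref{mix}) they give a polynomial bounded by $C^L$ for $|m_j|\le2$.

A term with $y\ne0,\one$ sums to $\mathcal D_2\big(\hat K^{7L-1}\mathcal D_1\hat K/(1-\hat K)\big)$. By (\ref{gap}) and (\ref{mix}), the sum of these is analytic for $|w_j|\le1+\gamma/8$ and bounded there by $C^LN$. Up to a function with the same properties, each term with $y=0$ or $y=\one$ equals $-\mathcal D_1\mathcal D_2\log(1\mp w_1w_2)$. By (\ref{contour}) the analytic terms contribute at most $C_*C^LN\varepsilon^2$. This is $O(\mathcal R^2)$, since $C^L=M^{O(1/\Lambda)}\le D$ and $NT^{10}\le D$. Expanding the logarithms gives
\begin{equation}\label{cheb}
\operatorname{Cum}\big(\Tr F_1(X),\Tr F_2(X)\big)=\sum_{k\ge1}k\,\omega_k\,c_k(F_1)c_k(F_2)+O(\mathcal R^2),
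\end{equation}
where
\[
\omega_k=(1+(-1)^{qk})(1+\varsigma^k),\qquad c_k(F)=\frac1{2\pi}\int_{-\pi}^\pi F(2a\cos\theta)e^{ik\theta}\,d\theta .
\]

It remains to evaluate this sum. Take a smooth cutoff of period $2\pi/b$, supported modulo the period in $(-\pi,0)$ if $4\mid q$ and in $(-\pi/2,0)$ otherwise. Let it equal one near the points of that interval where $\zeta\in\mathcal I$. Let $G(\theta)=\sum_kG_ke^{ik\theta}$ be its product with $F(2a\cos\theta)$. Then $F(2a\cos\theta)=G(\theta)+G(-\theta)$, up to an error $O(e^{-N^2})$ in the $C^2$ norm. So we may replace $c_k(F)=\overline{c_k(F^*)}$ by $G_k+G_{-k}$.

On the support of $G$ we have $d\zeta/d\theta>0$. The deformation used for (\ref{contour}), started from the real axis, therefore raises $\theta$. It gives $|G_{-k}|\le C_*\varepsilon$ for all $k\ge0$. Also $\sum_k|kG_k|\le C\|G\|_{C^2}\le C_*T^2$. With an error $O(T^2\varepsilon)=O(\mathcal R^2)$, the sum in (\ref{cheb}) is thus
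\[
\sum_{k\in\mathbb Z}k\,\omega_k|G_k|^2\quad\text{for }(F,F^*),\qquad\sum_{k\in\mathbb Z}k\,\omega_kG_k^2\quad\text{for }(F,F).
\]
If $q\not\equiv2\pmod4$, then $\omega_k=4$ whenever $G_k\ne0$. If $q\equiv2\pmod4$, then $\omega_k=2+2(-1)^k$. The support of $G(\theta)$ is disjoint from that of $G(-\theta)$, and in the latter case also from those of $G(\pi\pm\theta)$. By Parseval's identity the second sum vanishes, and so does the alternating part of the first. Finally
\[
\sum_{k\in\mathbb Z}k|G_k|^2=\frac1{2\pi i}\int_{-\pi}^\pi\bar G\,G'\,d\theta=b\,\frac t{2\pi}\int f(E)^2\,dE+O(e^{-N^2}).
\]
This gives (\ref{ramp}) with the stated values of $\kappa$, and completes the proof.\qed

\section{Scaled limits}\label{S4}

\subsection{The mean}
By Proposition \ref{P3}, $\rho_N$ is analytic and bounded in a complex neighbourhood of $\mathcal I$ of fixed width, and is bounded below on $\mathcal I$. Under double scaling its weak convergence is therefore uniform on $\mathcal I$. So in (\ref{dip}) it may be replaced by the limiting density of $H$.

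The integral in (\ref{mean}) equals $(2\pi i)^{-1}\oint F(z)\mathsf m(z)\,dz$. Applying (\ref{contour}), and taking $c_0$ small, we get
\begin{equation}\label{late}
|\langle Z\rangle|\le C_*(D\varepsilon+\mathcal R)=O(T^{-5})\qquad(\sigma t\ge\sqrt N).
\end{equation}
Now let $\sigma t\le\sqrt N$, and let $\chi$ be the point mass at $E$. Shift the integration in (\ref{mean}), near $E$, by $i\sigma^2t=O(1/N)$. The Gaussian integral gives
\begin{equation}\label{early}
\langle Z\rangle=\sqrt{2\pi}\,\sigma De^{itE-\sigma^2t^2/2}\big(\rho_N(E)+O(1/N)\big)+O(\mathcal R).
\end{equation}

\subsection{The dip, the ramp and the proof of Corollary \ref{C}}
The Cauchy--Schwarz inequality shows $\int f^2\ge c\sigma^2$. For $t\ge\sqrt N/\sigma$ the main term of (\ref{ramp}) is thus at least $c/T$, while $\mathcal R\le2T^{-5}$. By (\ref{late}) and Theorem \ref{T}, all cumulants of the normalised variable tend to those of a standard complex Gaussian. This proves part (1).

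For a point mass, $\int f^2=\sqrt\pi\sigma$. The bracket in (\ref{dip}) is at least $c_*\sigma^2(1+D^2e^{-\sigma^2t^2})$, as one sees by treating $\sigma t\le1$ and $\sigma t\ge1$ separately. It is therefore much larger than $\mathcal R^2$. Now write $\langle|Z|^2\rangle=|\langle Z\rangle|^2+S_N(t)$, and use (\ref{ramp}) with (\ref{late}) or (\ref{early}). This gives (\ref{dip}). Its two terms balance when $\sigma^2t^2=N\log2+O(\log\sigma^{-1})$, which locates the dip.\qed

\end{document}
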